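\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=30truemm,bottom=30truemm,left=22truemm,right=22truemm]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\Mod}{Mod}
\newcommand{\R}{\mathbb{R}}
\newcommand{\nl}[1]{\|#1\|_{H^1_\lambda}}
\newcommand{\OY}{O_{\mathcal Y}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fv}{\mathfrak v}

\title[Minimal mass blow-up on a curved Neumann boundary]{Minimal mass blow-up solutions for nonlinear Schr\"odinger equations on a domain with a curved Neumann boundary}
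\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper concerns the focusing mass-critical equation
\[
i\partial_tu+\Delta u+|u|^{\frac4N}u=0\ \text{ in }\Omega,\qquad \partial_\nu u=0\ \text{ on }\partial\Omega .
\]
In 2004 Banica predicted that, on a bounded plane domain, the critical mass for blow-up on the boundary is half the mass of the ground state. The known examples with this mass come from the pseudo-conformal solution and need a flat piece of boundary. We prove the prediction for every smooth bounded domain. At each boundary point of positive mean curvature, and for each value of the energy, we construct a blow-up solution with exactly half the mass of the ground state. The curvature drives the collapse, and the rate is $|t|^{-2/3}$ with an explicit constant. Conversely, there is no blow-up below this mass, and every finite time blow-up solution of this mass concentrates on the part of the boundary where the mean curvature is non-negative, at a rate that is at least ours. The results hold in all dimensions $N\geq2$. The solutions constructed are $H^2$ solutions for $N=2,3$ and weak $H^1$ solutions for $N\geq4$.
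\end{abstract}

\maketitle

\section{Introduction}
Let $N\geq2$, and let $\Omega\subset\R^N$ be a bounded or exterior domain with non-empty compact $C^\infty$ boundary and outer normal $\nu$. Our subject is the Neumann problem
\[
(\mathrm{NLS})\quad
\begin{cases}
i\partial_tu+\Delta u+|u|^{\frac4N}u=0&\text{in }\Omega,\\
\partial_\nu u=0&\text{on }\partial\Omega.
\end{cases}
\]
Its mass and energy are
\[
M(u):=\|u\|_2^2,\qquad E(u):=\frac12\|\nabla u\|_2^2-\int_\Omega F(u),\qquad F(u):=\frac{|u|^r}{r},\quad r:=2+\frac4N .
\]

We use two notions of solution. Put $H^2_\nu:=\{u\in H^2(\Omega)\mid\partial_\nu u=0\}$. If $N\leq3$, each initial value in $H^2_\nu$ generates a unique maximal \emph{strong solution} $u\in C(I,H^2_\nu)\cap C^1(I,L^2)$. It conserves $M$ and $E$, and it can be continued as long as its $H^2$ norm is bounded (see \cite{BG,Caz}). In any dimension, a \emph{weak solution} on an interval $I$ is a function
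\[
u\in L^\infty_{\rm loc}(I,H^1(\Omega))\cap W^{1,\infty}_{\rm loc}(I,H^1(\Omega)^*)
\]
that satisfies (NLS) in $H^1(\Omega)^*$ and has $\sup_{t\in I}E(u(t))<\infty$. A weak solution is continuous in $L^2$ and conserves $M$. Strong solutions are weak solutions. We say that $u$ \emph{blows up} at $T$ if $\|\nabla u(t)\|_2\to\infty$ as $t\nearrow T$.

\subsection{Critical problem}
Let $Q$ be the ground state, that is, the positive radial $H^1(\R^N)$ solution of $-\Delta Q+Q-Q^{1+4/N}=0$; it is unique by \cite{Kw}. On $\R^N$ there is no blow-up below the mass of $Q$ \cite{W83}. At that mass, the finite time blow-up solutions in $H^1$ are the images under the symmetries of
\[
|t|^{-\frac N2}Q\Big(\frac xt\Big)e^{i\frac{|x|^2}{4t}-\frac it},
\]
and their gradient grows like $|t|^{-1}$ \cite{Me93}.

On the half-space $\R^N_+=\{y_N>0\}$, even reflection reduces the Neumann problem to the problem on $\R^N$. The threshold is therefore
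\[
M_*:=\int_{\R^N_+}Q^2=\frac12\|Q\|_{L^2(\R^N)}^2,
\]
and the rate at the threshold is again $|t|^{-1}$. The sharp Gagliardo--Nirenberg inequality of \cite{W83} becomes
\begin{equation}\label{GN}
\int_{\R^N_+}F(v)\leq\frac12\Big(\frac{\|v\|_2^2}{M_*}\Big)^{\frac2N}\|\nabla v\|_2^2\qquad(v\in H^1(\R^N_+)).
\end{equation}
Equality holds exactly for the multiples of dilates of $Q$ centred on $\partial\R^N_+$. On $\R^N$ the inequality holds with $2M_*$ in place of $M_*$.

\subsection{Main results}
Let $H$ be the mean curvature of $\partial\Omega$, defined as the sum of the principal curvatures, with the sign for which $H=N-1$ on the unit ball. Put
\[
\fv:=\int_{\R^N_+}|y|^2Q^2,\qquad \fc:=\frac1{N+1}\int_{\R^N_+}y_N|\nabla Q|^2,
\]
\[
Q_{\lambda,p}(x):=\lambda^{-\frac N2}Q\Big(\frac{x-p}\lambda\Big),\qquad \nl w^2:=\|w\|_{L^2(\Omega)}^2+\lambda^2\|\nabla w\|_{L^2(\Omega)}^2 .
\]

\begin{theorem}[Existence of a minimal mass blow-up solution]\label{thm:exist}
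Let $p\in\partial\Omega$ satisfy $H(p)>0$, and let $E_0\in\R$. There are $t_0<0$, a weak solution $u$ of (NLS) on $[t_0,0)$ and a real function $\gamma$ such that $M(u)=M_*$, $E(u(t))\to E_0$ as $t\nearrow0$, and
\[
\big\|u(t)-e^{i\gamma(t)}Q_{\ell(t),p}\big\|_{H^1_{\ell(t)}}\leq C|t|^{\frac13},\qquad\text{where}\quad \ell(t):=\Big(\frac{18\,\fc\,H(p)}{\fv}\Big)^{\frac13}|t|^{\frac23}.
\]
In particular, $|u(t)|^2\rightharpoonup M_*\delta_p$ and $\ell(t)\|\nabla u(t)\|_2\to\|\nabla Q\|_{L^2(\R^N_+)}$. If $N\leq3$, then $u$ is a strong solution and $E(u)=E_0$.
\end{theorem}

The next two results show that the mass, the sign of the curvature and the rate in Theorem \ref{thm:exist} are the right ones.

\begin{theorem}[Non-existence of blow-up solutions]\label{thm:nonexist}
Let $u$ be a weak solution of (NLS). Assume either that $M(u)<M_*$, or that $M(u)=M_*$ and $H<0$ on all of $\partial\Omega$. Then $u$ is bounded in $H^1(\Omega)$. If $N=2$ and $u$ is a maximal strong solution, then $u$ is global.
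\end{theorem}

\begin{theorem}[Location and rate of minimal mass blow-up]\label{thm:rate}
Let $u$ be a weak solution of (NLS) with $M(u)=M_*$ that blows up at $T<\infty$. There are $\lambda(t)\to0$, $p(t)\in\partial\Omega$ and $\gamma(t)\in\R$ such that
\[
\big\|u(t)-e^{i\gamma(t)}Q_{\lambda(t),p(t)}\big\|_{H^1_{\lambda(t)}}\to0\quad(t\nearrow T),\qquad \liminf_{t\nearrow T}H(p(t))\geq0 .
\]
Moreover, with $H_T:=\limsup_{t\nearrow T}H(p(t))$,
\[
\limsup_{t\nearrow T}\frac{\lambda(t)}{(T-t)^{2/3}}\leq\Big(\frac{18\,\fc\,H_T}{\fv}\Big)^{\frac13}.
\]
\end{theorem}

Theorems \ref{thm:nonexist} and \ref{thm:rate} are proved in Appendix \ref{app:var}. If $\Omega$ is bounded, then $H>0$ at any point of $\overline\Omega$ that is farthest from the origin. This gives the following.

\begin{corollary}\label{cor:main}
On every smooth bounded domain, the least mass of a blow-up solution of (NLS) is $\frac12\|Q\|_{L^2(\R^N)}^2$. It is attained by solutions that blow up in finite time on the boundary.
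\end{corollary}

\subsection{Outline of proof}
We use the method by which Matsui \cite{Mat} treated the inverse potential; it descends from \cite{LMR,RS}. A perturbation whose relative size is a power of the scale $\lambda$ determines the law of collapse, and is absorbed in a profile built to a high order $K$. The remainder is controlled by an energy multiplied by $\lambda^{-m}$, where $m$ is large and $K>m$. The solution is a limit of solutions that start on the profile just before the blow-up time, as in \cite{Me90}. Our starting point is that flattening the boundary produces such a perturbation, of relative size $\lambda H(p)$.

Section \ref{sec:prelim} sets up boundary coordinates and a coercivity estimate. The profile is built in Section \ref{sec:profile}, and its energy gives the blow-up law in Section \ref{sec:law}.

The modulation parameters are estimated in Section \ref{sec:mod} and the remainder in Section \ref{sec:energy}. Section \ref{sec:boot} closes these estimates.

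Section \ref{sec:H2} gives an $H^2$ bound for $N\leq3$. We pass to the limit in Section \ref{sec:proof}.

\subsection{Previous results}
Minimal mass blow-up on domains was first studied under the Dirichlet condition.

\begin{theorem}[Burq, G\'erard and Tzvetkov \cite{BGT}]
Let $\Omega\subset\R^2$ be smooth and bounded. For each $x_0\in\Omega$, the cubic equation with the Dirichlet condition has a solution of mass $\|Q\|_{L^2(\R^2)}^2$ that blows up at $x_0$ with rate $(T-t)^{-1}$.
\end{theorem}

Banica \cite{Ban} proved that no Dirichlet solution of this mass blows up more slowly. She also discussed the Neumann problem in the plane \cite[Remark 1.9]{Ban}. She observed that the method of \cite{BGT} gives solutions of mass $M_*$ that blow up at a point near which the boundary is a straight line. She stated the expectation that $M_*$ is the critical mass for boundary blow-up on bounded domains, and noted as an obstacle that the best Gagliardo--Nirenberg constant was unknown in this setting. We know of no earlier construction at a point where the boundary is curved, even for the disc.

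Rates slower than $|t|^{-1}$ at minimal mass are known when an attractive term is added to the equation. The first example is the double power equation of Le Coz, Martel and Rapha\"el \cite{LMR}. The closest to our problem is the following.

\begin{theorem}[Matsui \cite{Mat}]\label{thm:Matsui}
Let $0<\sigma<\min\{\frac N2,1\}$. For each value of the energy, the equation
\[
i\partial_tu+\Delta u+|u|^{\frac4N}u+|x|^{-2\sigma}u=0\quad\text{in }\R^N
\]
has a radial solution with the mass of $Q$ that blows up at $t=0$ on a scale proportional to $|t|^{1/(1+\sigma)}$.
\end{theorem}

In one dimension, an attractive delta interaction gives the rate $|t|^{-2/3}$. See Tang and Xu \cite{TX} for the line, and Genoud, Le Coz and Royer \cite{GLR} for star graphs.

The role of the mean curvature in stationary Neumann problems is classical. The expansion in Lemma \ref{lem:action} with $b=0$, including the constant $\fc$, is that of Ni and Takagi \cite{NT}. Standing waves with mass near $M_*$ that concentrate on the boundary are studied in \cite{PPVV}.

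\subsection{Comments regarding the main results}
A boundary point of positive mean curvature acts like the case $\sigma=\frac12$ of Theorem \ref{thm:Matsui}. Here, however, the equation has a pure power nonlinearity and no potential. The rate $|t|^{-2/3}$ and the existence of minimal mass blow-up with negative energy come from the shape of the domain alone.

Three points of the construction differ from \cite{LMR,Mat}. There is no symmetry, so the bubble moves along the boundary and has $2(N-1)$ more parameters. We normalise the mass of the profile at every order, which makes the remaining solvability condition automatic. Finally, we keep the quadratic phase inside the profile, and then the energy of the remainder needs no virial or moment term.

The case $M(u)<M_*$ of Theorem \ref{thm:nonexist} is a standard concentration argument, included to make Corollary \ref{cor:main} complete. Corollary \ref{cor:GN} addresses the question on the best constant in \cite{Ban}.

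We do not prove uniqueness of the solutions in Theorem \ref{thm:exist}, nor convergence of $p(t)$ in Theorem \ref{thm:rate}. We do not decide which points with $H(p)=0$ carry minimal mass blow-up. For $N\geq4$ we do not claim that our weak solutions are determined by their initial values or conserve the energy.

\subsection{Notations}
We write $(u,v):=\re\int u\overline v$. Integrals and norms are over $\Omega$ for functions of $x$, and over $\R^N_+$ for functions of $y=(y',y_N)$. The indices $a,c$ run from $1$ to $N-1$, and repeated indices are summed. Put $f(u):=|u|^{4/N}u$, let $df$ be its real differential, and set
\[
\vartheta:=\min\Big\{1,\frac4N\Big\},\qquad \Lambda:=\frac N2+y\cdot\nabla,\qquad L_+:=-\Delta+1-\Big(1+\frac4N\Big)Q^{\frac4N},\qquad L_-:=-\Delta+1-Q^{\frac4N}.
\]
The operators $L_\pm$ act on $\R^N_+$ with the Neumann condition, and $\mathcal L\phi:=L_+\re\phi+iL_-\im\phi$.

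Let $\mathcal Y$ be the space of $\phi\in C^\infty(\overline{\R^N_+})$ such that each derivative of $\phi$ is bounded by $C\langle y\rangle^\kappa Q$ for some $C$ and $\kappa$. Let $\mathcal Y_0$ be the subspace on which $\partial_N\phi=0$ at $y_N=0$.

Constants in $\lesssim$ and $O(\cdot)$ may depend on $\Omega$, $p$, $E_0$ and the order $K$ of the profile. They never depend on the starting time $t_1$ or the truncation level $R$ introduced below. The constants $c_1$, $C_0$ and $m$ will be independent of $K$ as well.

\section{Preliminaries}\label{sec:prelim}

\subsection{Linearised operators}
The following facts are standard on $\R^N$ \cite{Kw,W85}, and pass to $\R^N_+$ by reflection. We have $Q\approx\langle y\rangle^{-(N-1)/2}e^{-|y|}$, and every derivative of $Q$ is $O(Q)$. The operator $L_-$ is non-negative with kernel $\Span\{Q\}$. The operator $L_+$ has kernel $\Span\{\partial_aQ\}$ and is non-negative on $\{Q\}^\perp$. Moreover,
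\begin{equation}\label{alg}
L_+\Lambda Q=-2Q,\qquad L_-(|y|^2Q)=-4\Lambda Q,\qquad L_-(y_aQ)=-2\partial_aQ,\qquad L_+\rho=|y|^2Q,
\end{equation}
where the last equation defines a radial function $\rho\in\mathcal Y_0$. Integration by parts gives
\begin{equation}\label{pairs}
(Q,\Lambda Q)=0,\qquad(|y|^2Q,\Lambda Q)=-\fv,\qquad(\rho,Q)=\frac\fv2,\qquad(y_aQ,\partial_cQ)=-\frac{M_*}2\delta_{ac}.
\end{equation}
If $v\perp Q$ and $\langle L_+v,v\rangle=0$, then $L_+v$ is a multiple of $Q$. Hence
\begin{equation}\label{null}
(\varepsilon,Q)=0\ \text{ and }\ \langle\mathcal L\varepsilon,\varepsilon\rangle\leq0\quad\Longrightarrow\quad\varepsilon\in\mathcal K:=\Span_\R\{\Lambda Q,\partial_aQ,iQ\}.
\end{equation}

\begin{lemma}\label{lem:solve}
If $g\in\mathcal Y$ is real and orthogonal to $\ker L_\pm$, then $L_\pm\phi=g$ has a real solution $\phi\in\mathcal Y_0$.
\end{lemma}

The proof is in Appendix \ref{app:solve}.

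\subsection{Boundary coordinates}
Fix $p\in\partial\Omega$. Near $p$, let $x_N$ be the distance to $\partial\Omega$. Let $x'$ be the geodesic normal coordinates on $\partial\Omega$, centred at $p$, of the nearest boundary point. Then $\Omega=\{x_N>0\}$, $\partial_\nu=-\partial_N$, the volume element is $J\,dx$, and $\Delta=g^{jl}\partial_j\partial_l+\Gamma^l\partial_l$. Here $g^{jN}=\delta_{jN}$ and
\begin{equation}\label{metric}
g^{ac}=\delta_{ac}+2k_{ac}x_N+O(|x|^2),\qquad J=1-Hx_N+O(|x|^2),\qquad\Gamma^l=-H\delta_{lN}+O(|x|),
\end{equation}
where $(k_{ac})$ is the second fundamental form at $p$ and $H=H(p)$ is its trace. These estimates are uniform in $p$.

Our parameters are $q=(\lambda,b,\beta,z,\gamma)$, with $\lambda>0$, $b,\gamma\in\R$ and $\beta,z\in\R^{N-1}\subset\R^N$. We always write $h:=\lambda^{1/2}$, and we work in the region
\[
\mathcal Q:=\{q\mid\lambda\leq\lambda_0,\ |b|\leq Bh,\ |\beta|\leq h^2,\ |z|\leq h^3\},\qquad B:=1+4\Big(\frac{\fc\max|H|}{\fv}\Big)^{\frac12}.
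\]
The number $\lambda_0$ is small and will be decreased finitely many times. Accordingly, we give $b,\lambda,\beta,z$ the \emph{weights} $1,2,2,3$. A \emph{polynomial} means a polynomial in these variables.

Let $\chi$ be a smooth radial function with $0\leq\chi\leq1$, equal to $1$ for $|y|\leq1$ and to $0$ for $|y|\geq2$, such that $\chi^{4/N}$ is also smooth. In the coordinates above, define
\[
T_q\psi(x):=\lambda^{-\frac N2}e^{i\gamma+i\varphi(y)}\chi\Big(\frac y{\log^2\lambda}\Big)\psi(y),\qquad y=\frac{x-z}\lambda,\qquad\varphi(y):=\beta\cdot y-\frac b4|y|^2,
\]
and extend it by zero to $\Omega$. The phase and the cut-off are even in $y_N$, so $T_q\mathcal Y_0\subset H^2_\nu$. For fixed $\phi,\psi\in\mathcal Y$ we have $(T_q\phi,T_q\psi)=(\phi,\psi)+O(h^2)$.

We write $\psi(q,y)=\OY(h^n)$ if $\psi$ is independent of $\gamma$ and is bounded by $Ch^n\langle y\rangle^\kappa Q$ for $q\in\mathcal Q$ and $|y|\leq2\log^2\lambda$, and if the same is true after applying any product of the fields
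\[
\partial_y,\quad\lambda\partial_\lambda,\quad h\partial_b,\quad h^2\partial_\beta,\quad h^3\partial_z .
\]
In that case $\nl{T_q\psi}\lesssim h^n$. In Sections \ref{sec:prelim} and \ref{sec:profile}, the symbol $O(h^n)$ for scalar functions of $q$ includes these derivatives too.

We write $O(h^\infty)$ for a function of $(q,x)$, supported in $|y|\leq2\log^2\lambda$, all of whose derivatives are bounded by every power of $h$. All errors caused by the cut-off are of this kind, because $Q\lesssim e^{-\log^2\lambda}$ where the cut-off differs from $1$.

Let $\theta$ and $\omega$ be polynomials with values in $\R$ and $\R^{N-1}$, whose terms have weight at least $2$ and $3$ respectively. Put
\[
\cD:=-b\lambda\partial_\lambda+(\theta-b^2)\partial_b+(\omega-b\beta)\cdot\partial_\beta+2\lambda\beta\cdot\partial_z,\qquad\cV:=\cD+(1+|\beta|^2)\partial_\gamma .
\]
We let $\cD$ act at fixed $y$ and $\cV$ at fixed $x$. Note that $\cD$ maps $\OY(h^n)$ to $\OY(h^{n+1})$, and similarly for scalar functions.

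\begin{lemma}\label{lem:conj}
If $\psi=\OY(1)$, then
\begin{align}
\cV T_q\psi&=T_q\big[i\psi+b\Lambda\psi+\cD\psi+\OY(h^2)\big]+O(h^\infty),\label{VT}\\
(i\cV+\lambda^2\Delta)T_q\psi&=T_q\Big[i\cD\psi+\Delta\psi-\psi+\Big(\frac\theta4|y|^2-\omega\cdot y\Big)\psi+\mathcal A\psi\Big]+O(h^\infty).\label{conj}
\end{align}
Here $\mathcal A$ is the operator
\[
\mathcal A:=e^{-i\varphi}\big\{(g^{jl}(z+\lambda y)-\delta_{jl})\partial_j\partial_l+\lambda\Gamma^l(z+\lambda y)\partial_l\big\}e^{i\varphi},
\]
and it satisfies
\begin{equation}\label{Aexp}
\mathcal A\psi=\lambda e^{-i\varphi}\big(2y_Nk_{ac}\partial_a\partial_c-H\partial_N\big)(e^{i\varphi}\psi)+\OY(h^4).
\end{equation}
\end{lemma}

\begin{proof}
We have $\cV y=by-2\beta=-2\nabla\varphi$ and $\Delta\varphi=-Nb/2$. Up to $O(h^\infty)$, therefore,
\begin{align*}
\cV T_q\psi&=T_q\big[\cD\psi+(b\Lambda-2\beta\cdot\nabla)\psi+i\big(1+|\beta|^2+\cD\varphi-2|\nabla\varphi|^2\big)\psi\big],\\
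\lambda^2\Delta T_q\psi&=T_q\big[\Delta\psi-i(b\Lambda-2\beta\cdot\nabla)\psi-|\nabla\varphi|^2\psi+\mathcal A\psi\big].
\end{align*}
The first line gives \eqref{VT}. Since $|\nabla\varphi|^2-|\beta|^2-\cD\varphi=\frac\theta4|y|^2-\omega\cdot y$, the two lines give \eqref{conj}. Finally, \eqref{Aexp} follows from \eqref{metric}, because $|z+\lambda y|\lesssim h^2\langle y\rangle$ and $x_N=\lambda y_N$.
\end{proof}

\subsection{Truncation of the nonlinearity}
Take $\zeta\in C^\infty(0,\infty)$ with $0\leq\zeta(\tau)\leq\tau^{4/N}$, equal to $\tau^{4/N}$ for $\tau\leq1$ and constant for $\tau\geq2$. For $R>0$ put $f_R(u):=R^{4/N}\zeta(|u|/R)u$. Let $F_R$ be its potential with $F_R(0)=0$, and let $E_R$ be the corresponding energy. We set $f_\infty:=f$. Then $f_R(u)=f(u)$ for $|u|\leq R$, and uniformly in $R$,
\begin{equation}\label{symb}
|d^jf_R(u)|\lesssim|u|^{1+\frac4N-j}\quad(j=0,1,2),\qquad|df_R(u)-df_R(v)|\lesssim(|u|+|v|)^{\frac4N-\vartheta}|u-v|^\vartheta .
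\end{equation}
For $R<\infty$ the map $f_R$ is globally Lipschitz. Hence (NLS) with $f_R$ in place of $f$ is globally well-posed in $L^2$, in every dimension. Data in $H^2_\nu$ give solutions in $C(\R,H^2_\nu)\cap C^1(\R,L^2)$ that conserve $M$ and $E_R$ \cite[Section 3.3]{Caz}.

We will combine \eqref{symb} with H\"older's inequality and the Gagliardo--Nirenberg inequality on $\Omega$, in the form
\begin{equation}\label{sob}
\lambda^2\|w\|_r^r\lesssim\nl w^r\qquad(0<\lambda\leq1).
\end{equation}

\subsection{Coercivity}
For $U,w\in H^1(\Omega)$, define
\[
\cH(U,w):=\frac12\nl w^2-\lambda^2\int_\Omega\big(F_R(U+w)-F_R(U)-\re(f_R(U)\overline w)\big).
\]

\begin{lemma}\label{lem:coer}
Let $\mathcal F\subset\mathcal Y$ be a finite set that contains $Q$, and assume that no non-zero element of $\mathcal K$ is orthogonal to $\mathcal F$. There are $c_1,\eta_0>0$, depending only on $\Omega$ and $\mathcal F$, with the following property. If $p\in\partial\Omega$, $q\in\mathcal Q$, $\|T_qQ\|_\infty\leq R\leq\infty$ and $\lambda+\nl{U-T_qQ}+\nl w\leq\eta_0$, then
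\[
c_1\nl w^2-\frac1{c_1}\sum_{\phi\in\mathcal F}(w,T_q\phi)^2\leq\cH(U,w)\leq\frac1{c_1}\nl w^2 .
\]
\end{lemma}

\begin{proof}
By Taylor's formula, \eqref{symb} and \eqref{sob},
\[
2\cH(U,w)=\nl w^2-\lambda^2(df(T_qQ)w,w)+O\big(\eta_0^\vartheta\nl w^2\big).
\]
The upper bound follows, and it suffices to prove the lower bound for the quadratic form on the right, for small $\lambda$. If it fails, there are $p_n$, $q_n$ and $w_n$ with $\lambda_n\to0$, $\|w_n\|_{H^1_{\lambda_n}}=1$ and
\[
1-\lambda_n^2(df(T_{q_n}Q)w_n,w_n)+n\sum_{\phi\in\mathcal F}(w_n,T_{q_n}\phi)^2\leq\frac1n .
\]
In the coordinates at $p_n$, put $\varepsilon_n(y):=\lambda_n^{N/2}e^{-i\gamma_n}w_n(z_n+\lambda_ny)$. On each half-ball, a subsequence converges weakly in $H^1$ and strongly in $L^2$ to a function $\varepsilon$ with $\|\varepsilon\|_{H^1(\R^N_+)}\leq1$. The phases $\varphi$ tend to zero locally uniformly, and $Q$ decays. Hence $\varepsilon\perp\mathcal F$ and $(df(Q)\varepsilon,\varepsilon)\geq1$. Thus $\varepsilon\neq0$ and $\langle\mathcal L\varepsilon,\varepsilon\rangle\leq0$, which contradicts \eqref{null} and the assumption on $\mathcal F$.
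\end{proof}

\section{Construction of a blow-up profile}\label{sec:profile}
From here to Section \ref{sec:proof}, the point $p$ of Theorem \ref{thm:exist} is fixed.

\begin{proposition}\label{prop:profile}
Let $K\geq4$. There are polynomials
\[
P=Q+\sum_{n=2}^KP_n,\qquad\theta=\sum_{n=2}^K\theta_n,\qquad\omega=\sum_{n=4}^K\omega_n,
\]
where the terms of index $n$ are homogeneous of weight $n$, the coefficients of $P_n$ belong to $\mathcal Y_0$, and $\theta,\omega$ are real, such that $U_q:=T_qP$ has the following properties on $\mathcal Q$.

(i) \emph{Equation and mass.} We have
\begin{gather}
\Psi_q:=i\cV U_q+\lambda^2\big(\Delta U_q+f(U_q)\big)=T_q\big[\OY(h^{K+1})\big]+O(h^\infty),\label{Psi}\\
M(U_q)=M_*+O(h^{K+1}).\label{mass}
\end{gather}

(ii) \emph{Derivatives in the parameters.} Put
\[
X:=(\lambda\partial_\lambda,\ \partial_b,\ \partial_\beta,\ \lambda\partial_z,\ \partial_\gamma),\qquad G:=\Big(-\Lambda Q,\ -\frac i4|y|^2Q,\ iy'Q,\ -\nabla_{y'}Q,\ iQ\Big).
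\]
Then $X_jU_q=T_q[G_j+\OY(h)]+O(h^\infty)$ for each of the $2N+1$ components.
\end{proposition}

\begin{proof}
Consider any polynomial $P$ with coefficients in $\mathcal Y_0$ such that $P-Q$ has weight at least $2$, and any $\theta,\omega$ as in Section \ref{sec:prelim}. Write $P=Q(1+Z)$. If $\lambda_0$ is small, then
\begin{equation}\label{Zsmall}
|Z|\leq\tfrac12\quad\text{for }|y|\leq2\log^2\lambda .
\end{equation}
So $f(P)=Q^{1+4/N}f(1+Z)$ is smooth in this region. By \eqref{conj}, $\Psi_q=T_q\mathcal S+O(h^\infty)$, where
\[
\mathcal S:=i\cD P+\Delta P-P+f(P)+\Big(\frac\theta4|y|^2-\omega\cdot y\Big)P+\mathcal AP .
\]
Apply Taylor's formula to $f(1+Z)$, $g^{jl}$, $\Gamma^l$ and $J$. For every $n$, we find that $\mathcal S$ is a polynomial with coefficients in $\mathcal Y$ plus $\OY(h^{n+1})$, and that $M(T_qP)$ is a polynomial plus $O(h^{n+1})$. Also, since $T_qP\in H^2_\nu$,
\begin{equation}\label{massid}
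\cV M(T_qP)=2(i\cV T_qP,iT_qP)=2(\Psi_q,iT_qP).
\end{equation}

We show by induction that the terms of weight at most $n$ can be chosen so that
\[
(I_n)\qquad\mathcal S=\OY(h^{n+1}),\qquad M(T_qP)=M_*+O(h^{n+1}).
\]
The choice $P=Q$, $\theta=0$, $\omega=0$ satisfies $(I_1)$. Let $n\geq2$ and assume $(I_{n-1})$. Denote by $\mathcal S_n$ and $M_n$ the terms of weight $n$ in $\mathcal S$ and $M(T_qP)$. The left side of \eqref{massid} is $O(h^{n+1})$, and the right side is $2(\im\mathcal S_n,Q)+O(h^{n+1})$. A homogeneous polynomial of weight $n$ that is $O(h^{n+1})$ on $\mathcal Q$ vanishes. Therefore
\begin{equation}\label{auto}
(\im\mathcal S_n,Q)=0 .
\end{equation}
We now solve, monomial by monomial, the system
\[
(S_n)\quad
\begin{cases}
L_+\re P_n=\re\mathcal S_n+\dfrac{\theta_n}4|y|^2Q-\omega_n\cdot yQ,\\[4pt]
L_-\im P_n=\im\mathcal S_n,\\[2pt]
2(\re P_n,Q)=-M_n .
\end{cases}
\]
The second equation is solvable by \eqref{auto} and Lemma \ref{lem:solve}. By \eqref{pairs}, there is a unique $\omega_n$ that makes $\re\mathcal S_n-\omega_n\cdot yQ$ orthogonal to all $\partial_aQ$. Let $\tilde P_n$ be a preimage of this function under $L_+$, and put $\re P_n:=\tilde P_n+\frac14\theta_n\rho$. Since $(\rho,Q)\neq0$, the third equation determines $\theta_n$.

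For $n=2$, \eqref{metric} and \eqref{Aexp} give
\[
\mathcal S_2=\lambda\big(2y_Nk_{ac}\partial_a\partial_cQ-H\partial_NQ\big),\qquad M_2=-\lambda H\int y_NQ^2 .
\]
The function $\mathcal S_2$ is real and even in $y'$. Hence $\omega_2=0$, and we can take $P_2$ and $\theta_2$ to be real multiples of $\lambda$. In particular, at every stage $\omega$ has weight at least $3$, and $\partial_bP$ and $\partial_\beta P$ are $\OY(h)$.

It follows that adding $(P_n,\theta_n,\omega_n)$ changes $i\cD P$ only by $\OY(h^{n+1})$. So it changes $\mathcal S$ by
\[
-\mathcal LP_n+\frac{\theta_n}4|y|^2Q-\omega_n\cdot yQ+\OY(h^{n+1}),
\]
and it changes the mass by $2(\re P_n,Q)+O(h^{n+1})$. Thus $(S_n)$ gives $(I_n)$.

The term $\mathcal S_3$ is the sum of $-ibP_2$ and the part of \eqref{Aexp}, with $\psi=Q$, that is linear in $b$. Both are purely imaginary, so $\omega_3=0$. This proves (i). For (ii), differentiate the definition of $T_qP$ and use that $XP=\OY(h)$, $P-Q=\OY(h^2)$ and $|\nabla\varphi|\lesssim h\langle y\rangle$.
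\end{proof}

We will impose orthogonality to the $2N+1$ functions
\[
(\phi_l):=\big(|y|^2Q,\ i\Lambda Q,\ i\nabla_{y'}Q,\ y'Q,\ i\rho\big).
\]
By parity and \eqref{pairs}, the matrix $\mathsf G:=((G_j,\phi_l))$ is triangular. Its diagonal entries are $\fv$, $\fv/4$, $-M_*/2$, $M_*/2$ and $\fv/2$, the third and fourth repeated $N-1$ times. So $\mathsf G$ is invertible.

\begin{lemma}[Decomposition]\label{lem:decomp}
Let $u\in C^1(\R,L^2)$ and $t'\in\R$, and let $q'$ be an interior point of $\mathcal Q$. Assume that $\|u(t')-U_{q'}\|_2\leq\sqrt{\lambda'}$ and that the relations
\begin{equation}\label{orth}
(u(t)-U_q,T_q\phi_l)=0\qquad(1\leq l\leq2N+1)
\end{equation}
hold for $(t,q)=(t',q')$. Then, near $(t',q')$, the solutions of \eqref{orth} form the graph of a $C^1$ function $q(t)$.
\end{lemma}

\begin{proof}
We have $\|X_jT_q\phi_l\|_2\lesssim1$. By Proposition \ref{prop:profile} (ii), applying $X_j$ to the left side of \eqref{orth} at $(t',q')$ gives $-\mathsf G_{jl}+O(h)$. The implicit function theorem applies.
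\end{proof}

\section{Approximate blow-up law}\label{sec:law}
Put $\mathcal I_\lambda(u):=\lambda^2E(u)+\frac12M(u)$.

\begin{lemma}\label{lem:action}
Let $\psi$ be either $P$ or $Q$. On $\mathcal Q$,
\[
\mathcal I_\lambda(T_q\psi)=\frac{M_*}2+\frac\fv8b^2-\fc H\lambda+O(h^3).
\]
For $\psi=Q$ this holds uniformly in $p\in\partial\Omega$, whatever the sign of $H(p)$.
\end{lemma}

\begin{proof}
Let $e(\psi):=\frac12|\nabla\psi|^2+\frac12|\psi|^2-F(\psi)$. Since $Q$ is a critical point of $\int e$ with critical value $M_*/2$, we have $\int e(\psi)=M_*/2+O(h^4)$. The phase $\varphi$ contributes
\[
\int\Big(\nabla\varphi\cdot\im(\overline\psi\nabla\psi)+\frac12|\nabla\varphi|^2|\psi|^2\Big)=\frac\fv8b^2+O(h^3).
\]
By \eqref{metric}, the metric contributes
\[
\lambda\int y_N\big(k_{ac}\partial_aQ\,\partial_cQ-He(Q)\big)+O(h^3).
\]
Multiplying the equation for $Q$ by $\frac12y_N^2\partial_NQ$ gives $\int y_Ne(Q)=\int y_N(\partial_NQ)^2$. Since $Q$ is radial, polar coordinates give
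\[
\int y_N\partial_aQ\,\partial_cQ=\fc\,\delta_{ac},\qquad\int y_N(\partial_NQ)^2=2\fc .
\]
So the contribution of the metric is $\lambda(\fc H-2\fc H)+O(h^3)$.
\end{proof}

Set $\mu:=4\fc H/\fv>0$. Lemma \ref{lem:action} and \eqref{mass} give
\begin{equation}\label{energy}
\lambda^2E(U_q)=\frac\fv8(b^2-2\mu\lambda)+O(h^3).
\end{equation}
Bounded energy thus forces $b^2\sim2\mu\lambda$. With $\lambda\,\partial_t\lambda=-b$, this suggests the law $\lambda^{3/2}=\frac32\sqrt{2\mu}\,|t|$. Its solution is the function $\ell$ of Theorem \ref{thm:exist}.

\begin{lemma}\label{lem:initial}
For every sufficiently small $\lambda_1>0$ there is $b_1\in(\sqrt{\mu\lambda_1},2\sqrt{\mu\lambda_1})$ such that $q_1:=(\lambda_1,b_1,0,0,0)$ satisfies $E(U_{q_1})=E_0$.
\end{lemma}

\begin{proof}
By \eqref{energy}, the energy tends to $-\infty$ at the left end of the interval and to $+\infty$ at the right end, as $\lambda_1\to0$. It is continuous in $b_1$.
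\end{proof}

\section{Uniform estimates for the decomposition}\label{sec:mod}
Assume from now on that $K\geq6$ and $(K-1)\vartheta\geq2$. Define $t_0<0$ by $\ell(t_0)=\lambda_0/2$. Let $t_1\in(t_0,0)$ and $\lambda_1:=\ell(t_1)$, and take $q_1$ from Lemma \ref{lem:initial}. Choose $R<\infty$ larger than $\|U_q\|_\infty$ and $\|T_qQ\|_\infty$ for all $q\in\mathcal Q$ with $\lambda\geq\lambda_1/2$. Let $u$ be the global solution of
\begin{equation}\label{trunc}
i\partial_tu+\Delta u+f_R(u)=0,\qquad\partial_\nu u=0,\qquad u(t_1)=U_{q_1}.
\end{equation}
Then $E_R(u)=E_0$. By Lemma \ref{lem:decomp}, near $t_1$ we can write
\[
u=U+w,\qquad U:=U_{q(t)},\qquad(w,T_q\phi_l)=0,
\]
where $q(t)$ is $C^1$, $q(t_1)=q_1$ and $w(t_1)=0$. Let $t_*\in[t_0,t_1)$ be the smallest time such that this decomposition extends to $(t_*,t_1]$ with
\begin{equation}\label{boot}
\frac{\lambda_1}2\leq\lambda\leq\lambda_0,\qquad\sqrt\mu\,h\leq b\leq2\sqrt\mu\,h,\qquad|\beta|\leq h^2,\qquad|z|\leq h^3,\qquad\nl w\leq h^{K-1}.
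\end{equation}
In Sections \ref{sec:mod} and \ref{sec:energy} we work on $(t_*,t_1]$.

Introduce the rescaled time $s$ by $\partial_s=\lambda^2\partial_t$, and put
\[
\Mod:=\Big(\frac{\lambda_s}\lambda+b,\ \ b_s+b^2-\theta,\ \ \beta_s+b\beta-\omega,\ \ \frac{z_s}\lambda-2\beta,\ \ \gamma_s-1-|\beta|^2\Big).
\]
On functions of $q$ we then have $\partial_s=\cV+\Mod\cdot X$. The remainder satisfies
\begin{equation}\label{weq}
\partial_sw=i\lambda^2(\Delta w+\cG)+i\cR,\qquad\cG:=f_R(U+w)-f(U),\qquad\cR:=\Psi_q+i\Mod\cdot XU .
\end{equation}
Put $\cN:=\cG-df(U)w$. By \eqref{symb} and \eqref{sob}, for every $v\in H^1(\Omega)$,
\begin{equation}\label{nonlin}
\lambda^2|(\cG,v)|\lesssim\nl w\nl v,\qquad\lambda^2|(\cN,v)|\lesssim\nl w^{1+\vartheta}\nl v .
\end{equation}

\begin{lemma}\label{lem:mod}
We have $|(w,T_qQ)|+|\Mod|+\nl\cR\lesssim h^{K+1}$.
\end{lemma}

\begin{proof}
Conservation of mass, \eqref{mass} and $\lambda_1\leq2\lambda$ give
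\[
2(w,U)+\|w\|_2^2=M(U_{q_1})-M(U)=O(h^{K+1}).
\]
Since $\|U-T_qQ\|_2\lesssim h^2$, the bound on $(w,T_qQ)$ follows from \eqref{boot}.

Next, let $v:=T_q(-i\phi_l)\in H^2_\nu$. Differentiate $(w,T_q\phi_l)=0$, and use \eqref{weq} and the symmetry of $\Delta$ and $df(U)$. This gives
\begin{equation}\label{modsys}
\sum_j\Mod_j\big\{(X_jU,T_q\phi_l)-(w,X_jT_q\phi_l)\big\}=\big(w,(i\cV+\lambda^2\Delta+\lambda^2df(U))v\big)+\lambda^2(\cN,v)+(\Psi_q,v).
\end{equation}
The matrix on the left is $\mathsf G+O(h)$. The last two terms are $O(h^{K+1})$ by \eqref{nonlin}, \eqref{Psi} and $(K-1)\vartheta\geq2$.

By \eqref{conj}, \eqref{Aexp}, \eqref{Zsmall} and $P-Q=\OY(h^2)$,
\[
\big\|(i\cV+\lambda^2\Delta+\lambda^2df(U))v+T_q\mathcal L(-i\phi_l)\big\|_2\lesssim h^2 .
\]
By \eqref{alg}, the five types of functions $\mathcal L(-i\phi_l)$ are
\[
4i\Lambda Q,\qquad-2Q,\qquad0,\qquad2i\nabla_{y'}Q,\qquad|y|^2Q .
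\]
Each is a real multiple of $Q$ or of one of the $\phi_l$. So the first term on the right of \eqref{modsys} is bounded by $C|(w,T_qQ)|+Ch^2\|w\|_2\lesssim h^{K+1}$. This proves the bound on $\Mod$. The bound on $\cR$ then follows from Proposition \ref{prop:profile}.
\end{proof}

In particular, $\lambda_s/\lambda\leq-\frac12\sqrt\mu\,h$. Thus $\lambda$ is decreasing in time and $h_s\leq-\frac14\sqrt\mu\,h^2$. If $s_1$ is the value of $s$ at $t_1$, it follows that
\begin{equation}\label{integ}
\int_s^{s_1}h^n\,ds'\lesssim h(s)^{n-1}\qquad(n\geq2).
\end{equation}

\section{Modified energy function}\label{sec:energy}
Write $\cH:=\cH(U,w)$. Following \cite{Mat}, we study $S:=\lambda^{-m}\cH$ for a large integer $m$.

\begin{lemma}[Coercivity of $\cH$]\label{lem:Hcoer}
There is $c_1>0$, independent of $K$, such that
\[
c_1\nl w^2-Ch^{2K+2}\leq\cH\leq c_1^{-1}\nl w^2 .
\]
\end{lemma}

\begin{proof}
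By \eqref{pairs}, Lemma \ref{lem:coer} applies to $\mathcal F=\{Q,|y|^2Q,y_aQ,i\rho\}$. The products $(w,T_q\phi)$ vanish except for $\phi=Q$, which is estimated in Lemma \ref{lem:mod}.
\end{proof}

\begin{lemma}[Variation of $\cH$]\label{lem:Hder}
There is $C_0$, independent of $K$, such that for $\lambda_0$ small (depending on $K$)
\[
|\partial_s\cH|\leq C_0h\nl w^2+Ch^{2K+1}.
\]
\end{lemma}

\begin{proof}
Define $\mathcal E$ by $\cH=\lambda^2\mathcal E+\frac12\|w\|_2^2$. Since $w\in C(H^2_\nu)\cap C^1(L^2)$, equation \eqref{weq} gives
\[
\partial_s\mathcal E=-(\Delta w+\cG,i\cR)-(\cN,\partial_sU),\qquad\frac12\partial_s\|w\|_2^2=\lambda^2(i\cG,w)+(w,i\cR).
\]
Gauge invariance gives $(f_R(v),iv)=0$ for every $v$, and $df(U)(iU)=if(U)$. Hence $(\cN,iU)=(i\cG,w)$, and
\begin{equation}\label{Hder}
\partial_s\cH=2\frac{\lambda_s}\lambda\lambda^2\mathcal E-\lambda^2(\cN,\partial_sU-iU)+\lambda^2(\nabla w,i\nabla\cR)+(w-\lambda^2\cG,i\cR).
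\end{equation}
We write $C'$ for constants that are independent of $K$.

The first term is at most $C'h\nl w^2$ in absolute value, because $|\lambda_s/\lambda|\leq3\sqrt\mu\,h$ and $|\lambda^2\mathcal E|\leq C'\nl w^2$. The last two terms are $O(h^{K+1}\nl w)$, by \eqref{nonlin} and Lemma \ref{lem:mod}.

For the second term, use \eqref{VT}, Proposition \ref{prop:profile} (ii) and Lemma \ref{lem:mod}. They give
\[
\partial_sU-iU=T_q[b\Lambda Q+\psi]+v,\qquad|\psi|\lesssim h^2\langle y\rangle^\kappa Q,\qquad\nl v\lesssim h^{K+1}.
\]
By \eqref{nonlin}, $v$ contributes $O(h^{K+1}\nl w)$. On the support of $U$ we have $|y|\leq2\log^2\lambda$. So for small $\lambda_0$, \eqref{Zsmall} gives
\[
|T_q[b\Lambda Q+\psi]|\leq C'h\langle y\rangle|U|,\qquad\lambda^2\langle y\rangle|U|^{\frac4N}\leq C'.
\]
Treating the cases $|w|\leq|U|/2$ and $|w|>|U|/2$ separately, we get from \eqref{symb} that
\[
|U||\cN|\leq C'\big(|U|^{\frac4N}|w|^2+|w|^r\big).
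\]
Therefore, by \eqref{sob} and \eqref{boot},
\[
\lambda^2\big|(\cN,T_q[b\Lambda Q+\psi])\big|\leq C'h\big(\|w\|_2^2+\log^2\lambda\,\nl w^r\big)\leq C'h\nl w^2 .
\]
To conclude, use $Ch^{K+1}\nl w\leq h\nl w^2+C^2h^{2K+1}$.
\end{proof}

We now fix an integer $m$ with $\frac12m\sqrt\mu\,c_1\geq C_0$, and then $K>m$. This is possible because $c_1$ and $C_0$ do not depend on $K$.

\begin{lemma}[Variation of $S$]\label{lem:Sder}
We have $\partial_sS\geq-Ch^{2K+1-2m}$.
\end{lemma}

\begin{proof}
We have $\frac12\sqrt\mu\,h\leq-\lambda_s/\lambda\leq3\sqrt\mu\,h$. By Lemmas \ref{lem:Hcoer} and \ref{lem:Hder},
\[
\lambda^m\partial_sS=-m\frac{\lambda_s}\lambda\cH+\partial_s\cH\geq\Big(\frac12m\sqrt\mu\,c_1-C_0\Big)h\nl w^2-Ch^{2K+1}.\qedhere
\]
\end{proof}

\section{Bootstrap}\label{sec:boot}

\begin{proposition}\label{prop:boot}
If $\lambda_0$ is small enough, independently of $t_1$, then the decomposition and \eqref{boot} hold on $[t_0,t_1]$. On this interval,
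\begin{gather}
\nl w\lesssim h^K,\qquad|E(U)-E_0|\lesssim h^{K-4},\label{final1}\\
|b-\sqrt{2\mu}\,h|\lesssim h^2,\qquad|\beta|\lesssim h^3,\qquad|z|\lesssim h^4,\qquad\Big|\frac{\lambda(t)}{\ell(t)}-1\Big|\lesssim|t|^{\frac13}.\label{final2}
\end{gather}
\end{proposition}

\begin{proof}
We first prove the estimates on $(t_*,t_1]$. Since $S(s_1)=0$, Lemma \ref{lem:Sder} and \eqref{integ} give $S\leq Ch^{2K-2m}$. Lemma \ref{lem:Hcoer} then gives $\nl w\lesssim h^K$.

By \eqref{symb} and \eqref{sob},
\[
|E_0-E(U)|=|E_R(U+w)-E_R(U)|\lesssim\lambda^{-2}\nl w .
\]
This completes \eqref{final1}. By \eqref{energy}, $b^2=2\mu h^2+O(h^3)$. As $b>0$, the estimate for $b$ follows.

Since $\omega=O(h^4)$, Lemma \ref{lem:mod} gives
\[
\partial_s\Big(\frac\beta\lambda\Big)=\frac{\omega+O(h^{K+1})}\lambda=O(h^2).
\]
We have $\beta(t_1)=0$, so \eqref{integ} yields $|\beta|\lesssim h^3$. Then $z_s=2\lambda\beta+O(h^{K+3})=O(h^5)$, and $z(t_1)=0$ yields $|z|\lesssim h^4$.

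We convert to the original time. We have
\[
\partial_t\big(\lambda^{\frac32}\big)=\frac3{2h}\frac{\lambda_s}\lambda=-\frac32\sqrt{2\mu}+O(h)=\partial_t\big(\ell^{\frac32}\big)+O(h).
\]
Since $\lambda(t_1)=\ell(t_1)$ and $h$ is decreasing, $|\lambda^{3/2}-\ell^{3/2}|\lesssim h|t|$. Thus $\lambda/\ell=1+O(h)$ and $h\approx|t|^{1/3}$, which completes \eqref{final2}.

The derivative of $q$ is bounded on $(t_*,t_1]$, so the decomposition and these estimates extend to $t_*$. For small $\lambda_0$, the estimates and $\lambda\geq\lambda_1$ make every inequality in \eqref{boot} strict at $t_*$. If $t_*>t_0$, Lemma \ref{lem:decomp} would extend the decomposition and \eqref{boot} beyond $t_*$. Hence $t_*=t_0$.
\end{proof}

\section{Estimates in $H^2$}\label{sec:H2}
The next lemma corrects the $L^2$ norm of the time derivative by a lower order term. This is a known device for $H^2$ bounds on domains; see \cite{OV}.

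\begin{lemma}\label{lem:H2}
Let $N\leq3$. If $K$ is large enough and $\lambda_0$ is small enough, then $\|w\|_{H^2}\lesssim1$ on $[t_0,t_1]$.
\end{lemma}

\begin{proof}
In this proof, $A$ denotes exponents that depend only on $N$. Put
\[
W:=\lambda^{-2}\cV U_q,\qquad Y:=\partial_tu-W\in C([t_0,t_1],L^2).
\]
By \eqref{weq},
\[
Y=\partial_tw+\lambda^{-2}\Mod\cdot XU=i(\Delta w+\cG)+i\lambda^{-2}\Psi_q .
\]
Since $H^1\subset L^{2+8/N}$, \eqref{final1} gives $\|\cG\|_2\lesssim h^{K-A}$. Hence
\begin{equation}\label{Yw}
\|\partial_tw-Y\|_2+\|\Delta w+iY\|_2+\|w\|_{H^1}\lesssim h^{K-A}.
\end{equation}
In particular, $\|Y(t_1)\|_2\lesssim h(t_1)^{K-A}$. It suffices to improve the bound $\|Y\|_2\leq1$ on any interval $[t,t_1]$ on which it holds. On such an interval $\|w\|_{H^2}\lesssim1$, and so
\[
\|w\|_\infty\lesssim\|w\|_2^{\frac14}\|w\|_{H^2}^{\frac34}\lesssim h^{\frac K4}.
\]

Differentiate \eqref{trunc} in $t$, and apply $\lambda^{-2}\cV$ to the identity $iW+\Delta U_q+f(U_q)=\lambda^{-2}\Psi_q$. Subtracting, we find that $i\partial_tY+\Delta Y+df(U)Y=\Xi$ in $(H^2_\nu)^*$, where
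\[
\Xi:=-\big(df_R(u)-df(U)\big)(Y+W)-\lambda^{-2}\cV(\lambda^{-2}\Psi_q)-i\lambda^{-2}\Mod\cdot XW .
\]
By \eqref{symb} with $\vartheta=1$, \eqref{Psi} and Lemma \ref{lem:mod}, we have $\|\Xi\|_2\lesssim h^{K/4-A}$. Write $df(U)Y=g_1Y+g_2\overline Y$, where $g_1$ is real and $g_2=\frac2N|U|^{4/N-2}U^2$. Duhamel's formula gives
\[
\frac d{dt}\|Y\|_2^2=2\re\int ig_2\overline Y^2+O(h^{\frac K4-A}).
\]

Since $4/N>1$, the function $g_2$ is $C^1$, and $|g_2|+|\nabla g_2|+|\partial_tg_2|\lesssim h^{-A}$. Put $\mathcal B:=\re\int g_2\nabla\overline w\cdot\nabla\overline w$. Using $\partial_\nu w=0$ and then \eqref{Yw}, we obtain
\begin{align*}
\frac{d\mathcal B}{dt}&=\re\int\partial_tg_2\,\nabla\overline w\cdot\nabla\overline w-2\re\int\big(g_2\Delta\overline w+\nabla g_2\cdot\nabla\overline w\big)\partial_t\overline w\\
&=-2\re\int ig_2\overline Y^2+O(h^{K-A}).
\end{align*}
Also $|\mathcal B|\lesssim h^{K-A}$. For large $K$, the derivative of $\|Y\|_2^2+\mathcal B$ is therefore $O(h)$. Integrating from $t_1$ gives $\|Y\|_2^2\lesssim h$, which is less than $\frac12$ for small $\lambda_0$.
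\end{proof}

\section{Proof of Theorem \ref{thm:exist}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Fix $K$ and $\lambda_0$ so that the results above hold. Let $t_n\nearrow0$. Let $u_n$ be the solution of \eqref{trunc} with $t_1=t_n$ and truncation level $R_n\to\infty$, and let $q_n$ be its parameters. We add a multiple of $2\pi$ to $\gamma_n$ so that $\gamma_n(t_0)\in[0,2\pi)$.

By Proposition \ref{prop:boot} and Lemma \ref{lem:mod}, on each compact subinterval of $[t_0,0)$ the functions $q_n$ are uniformly Lipschitz and $u_n$ is bounded in $L^\infty(H^1)\cap W^{1,\infty}((H^1)^*)$. Along a subsequence, $q_n\to q$ locally uniformly, and $u_n(t)\rightharpoonup u(t)$ in $H^1(\Omega)$ for every $t\in[t_0,0)$.

By Rellich's theorem, $u_n(t)\to u(t)$ in $L^r$ on bounded subsets of $\Omega$. With \eqref{symb}, this gives $f_{R_n}(u_n(t))\rightharpoonup f(u(t))$ in $L^{r/(r-1)}(\Omega)$. Hence $u$ satisfies (NLS) in $H^1(\Omega)^*$, and its mass is constant.

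The estimates \eqref{final1} and \eqref{final2} pass to the limit, with $w=u-U_{q(t)}$. So \eqref{mass} gives
\[
M(u)=\lim_{t\nearrow0}M(U_{q(t)})=M_*,
\]
and \eqref{final1} gives $E(u(t))=E_0+O(h^{K-4})$. Thus $u$ is a weak solution, and $E(u(t))\to E_0$.

The boundary coordinates agree with Euclidean coordinates centred at $p$ up to $O(|x|^2)$. By \eqref{final2}, each of $b$, $\beta$, $z/\lambda$ and $\lambda/\ell-1$ is $O(|t|^{1/3})$. Since also $P-Q=\OY(h^2)$,
\[
\big\|U_{q(t)}-e^{i\gamma(t)}Q_{\ell(t),p}\big\|_{H^1_{\ell(t)}}\lesssim|t|^{\frac13}.
\]
Together with \eqref{final1}, this is the estimate in the theorem.

Finally, let $N\leq3$. By Lemma \ref{lem:H2}, $u$ is locally bounded with values in $H^2_\nu\subset L^\infty$. On each compact subinterval it therefore solves the truncated equation for large $R$. By uniqueness for that equation, $u$ is a strong solution and conserves the energy. Hence $E(u)=E_0$.
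\end{proof}

\appendix

\section{Proof of Theorems \ref{thm:nonexist} and \ref{thm:rate}}\label{app:var}
For $v\in H^1(\Omega)\setminus\{0\}$, define $\lambda(v)>0$ by
\[
\lambda(v)^2\int_\Omega F(v)=\int_{\R^N_+}F(Q)=\frac12\|\nabla Q\|_2^2 .
\]

We use the profile decomposition of Hmidi and Keraani \cite[Proposition 3.1]{HK}. It states that a bounded sequence in $H^1(\R^N)$ has a subsequence that can be written, for every $l$, as
\[
v_n=\sum_{j\leq l}V^j(\cdot-x_n^j)+v_n^l,\qquad\lim_{l\to\infty}\limsup_{n\to\infty}\|v_n^l\|_r=0 .
\]
Here $V^j\in H^1(\R^N)$, and $|x_n^j-x_n^k|\to\infty$ for $j\neq k$. These properties imply $v_n(\cdot+x_n^j)\rightharpoonup V^j$.

\begin{lemma}\label{lem:conc}
Assume that $M(u_n)\leq M_*$, $\sup_nE(u_n)<\infty$ and $\|\nabla u_n\|_2\to\infty$. Then $\lambda_n:=\lambda(u_n)\to0$, and there are $p_n\in\partial\Omega$ and $\gamma_n\in\R$ such that
\begin{equation}\label{close}
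\big\|u_n-e^{i\gamma_n}Q_{\lambda_n,p_n}\big\|_{H^1_{\lambda_n}}\to0 .
\end{equation}
In particular, $M(u_n)\to M_*$.
\end{lemma}

\begin{proof}
The energy bound gives $\int F(u_n)\to\infty$, so $\lambda_n\to0$. It suffices to prove \eqref{close} along a subsequence of any given subsequence. On $\Omega_n:=\Omega/\lambda_n$, the functions $v_n:=\lambda_n^{N/2}u_n(\lambda_n\cdot)$ satisfy
\begin{equation}\label{vn}
\int_{\Omega_n}F(v_n)=\frac12\|\nabla Q\|_2^2,\qquad\limsup_{n\to\infty}\int_{\Omega_n}|\nabla v_n|^2\leq\|\nabla Q\|_2^2,\qquad\int_{\Omega_n}|v_n|^2\leq M_* .
\end{equation}
Extend $u_n$ to $\R^N$ by an operator that is bounded on both $L^2$ and $H^1$. Then $v_n$ is bounded in $H^1(\R^N)$, and we apply the profile decomposition. After a diagonal extraction, $\Omega_n-x_n^j$ converges locally to a set $\Omega^j$, which is empty, a half-space or $\R^N$.

Put $m_j:=\int_{\Omega^j}|V^j|^2$ and $a_j:=\int_{\Omega^j}|\nabla V^j|^2$. Weak lower semicontinuity on disjoint balls gives $\sum_jm_j\leq M_*$ and $\sum_ja_j\leq\|\nabla Q\|_2^2$. By the decomposition and \eqref{GN},
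\[
\frac12\|\nabla Q\|_2^2=\sum_j\int_{\Omega^j}F(V^j)\leq\frac12\sum_j\Big(\frac{m_j}{M_*}\Big)^{\frac2N}a_j\leq\frac12\|\nabla Q\|_2^2 .
\]
So for one index $j$ we have $m_j=M_*$, $a_j=\|\nabla Q\|_2^2$, and equality in \eqref{GN}. This excludes $\Omega^j=\R^N$. Hence $\Omega^j$ is a half-space, on which $V^j=e^{i\gamma}Q(\cdot-\xi)$ with $\xi\in\partial\Omega^j$.

Let $p_n$ be the point of $\partial\Omega$ nearest to $\lambda_n(x_n^j+\xi)$. Then $p_n/\lambda_n-x_n^j\to\xi$. Expand the square of the norm in \eqref{close}, with $\gamma_n=\gamma$. Weak convergence and \eqref{vn} show that it tends to zero.
\end{proof}

\begin{lemma}\label{lem:lower}
Assume that $M(u_n)\leq M_*$, and that \eqref{close} holds for some $\lambda_n\to0$, $p_n\in\partial\Omega$ and $\gamma_n$. Then
\[
\liminf_{n\to\infty}\big(\lambda_nE(u_n)+\fc H(p_n)\big)\geq0 .
\]
\end{lemma}

\begin{proof}
Choose $(\lambda,p,\gamma)\in[\lambda_n/2,2\lambda_n]\times\partial\Omega\times\R$ that minimises $\|u_n-e^{i\gamma}Q_{\lambda,p}\|_2$. The minimum tends to zero, so
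\[
\lambda/\lambda_n\to1,\qquad|p-p_n|/\lambda_n\to0,\qquad e^{i(\gamma-\gamma_n)}\to1 .
\]
Hence $u_n-e^{i\gamma}Q_{\lambda,p}$ tends to zero in $H^1_\lambda$. For large $n$, it is orthogonal to the derivatives of $e^{i\gamma}Q_{\lambda,p}$ with respect to $\lambda$, $p\in\partial\Omega$ and $\gamma$.

Use the boundary coordinates at $p$, and put $q:=(\lambda,0,0,0,\gamma)$, $U:=T_qQ$ and $w:=u_n-U$. Passing from Euclidean to boundary coordinates changes $e^{i\gamma}Q_{\lambda,p}$ and its normalised derivatives by $O(\lambda)$ in $H^1_\lambda$. Therefore $\nl w\to0$ and
\[
(w,T_q\phi)=O(\lambda)\qquad\text{for }\phi\in\{\Lambda Q,\partial_aQ,iQ\}.
\]
Let $\delta:=M_*-M(u_n)$, so that $0\leq\delta\to0$. Since $M(U)=M_*+O(\lambda)$, we have $|(w,U)|\lesssim\delta+\lambda+\|w\|_2^2$.

By \eqref{metric}, $\mathcal I_\lambda'(U)=U-\lambda^2(\Delta U+f(U))$ is $O(\lambda)$ in $L^2$. With $R=\infty$ in the definition of $\cH$,
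\[
\lambda^2E(u_n)=\mathcal I_\lambda(U)-\frac{M_*}2+\frac\delta2+(\mathcal I_\lambda'(U),w)+\cH(U,w).
\]
Apply Lemma \ref{lem:action}, and Lemma \ref{lem:coer} with $\mathcal F=\{Q,\Lambda Q,\partial_aQ,iQ\}$. For large $n$,
\begin{align*}
\lambda^2E(u_n)&\geq-\fc H(p)\lambda+\frac\delta2+c_1\nl w^2-C\big(\lambda^{\frac32}+\lambda\|w\|_2+\delta^2+\|w\|_2^4\big)\\
&\geq-\fc H(p)\lambda-C\lambda^{\frac32}.
\end{align*}
Divide by $\lambda$, and use $\lambda/\lambda_n\to1$ and $H(p)-H(p_n)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonexist}]
Suppose that $\|\nabla u(t_n)\|_2\to\infty$ along some sequence. Lemma \ref{lem:conc} gives $M(u)=M_*$. Since $\limsup\lambda_nE(u(t_n))\leq0$, Lemma \ref{lem:lower} gives $\liminf H(p_n)\geq0$. Each of the two assumptions is contradicted, so $u$ is bounded in $H^1$.

Let $N=2$ and let $u$ be a strong solution. The $H^1$ bound and the equation give $\|u\|_{H^2}\lesssim1+\|\partial_tu\|_2$. The Brezis--Gallou\"et inequality \cite{BG} states that $\|u\|_\infty^2\lesssim\log(2+\|u\|_{H^2})$ on bounded subsets of $H^1$. Hence
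\[
\Big|\frac d{dt}\|\partial_tu\|_2^2\Big|\lesssim\|u\|_\infty^2\|\partial_tu\|_2^2\lesssim\log\big(2+\|\partial_tu\|_2\big)\|\partial_tu\|_2^2 .
\]
So the $H^2$ norm is bounded on bounded time intervals, and $u$ is global.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Put $\lambda(t):=\lambda(u(t))$. This function is continuous, because $u$ is continuous in $L^r$. Lemmas \ref{lem:conc} and \ref{lem:lower} give all the assertions except the last. For the last one we localise Banica's idea \cite{Ban} of testing a lower bound for the energy on $e^{i\tau\psi}u$.

Fix $H_1>H_T$ and $\eta\in(0,1)$, and put $\sigma_1:=(8\fc H_1/\fv)^{1/2}$. Choose $A$ so large that $\fv_A:=\int\min\{|y|,A\}^2Q^2$ satisfies
\[
\sqrt{\fv_A}-\eta\sqrt\fv>\eta(1-\eta)\sqrt\fv .
\]
Consider times $t_1<t_2<T$ such that, with $\lambda_1:=\lambda(t_1)$, we have $\lambda(t_2)=\eta\lambda_1$ and $\eta\lambda_1\leq\lambda\leq\lambda_1$ on $[t_1,t_2]$. We claim that, if $t_1$ is close enough to $T$, then
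\begin{equation}\label{step}
t_2-t_1\geq\sigma_1^{-1}\eta^{\frac32}(1-\eta)\lambda_1^{\frac32}.
\end{equation}
Below, $o(1)$ refers to $t_1\nearrow T$ and is uniform for $t\in[t_1,t_2]$.

Put
\[
\psi(x):=\min\Big\{\frac{|x-p(t_2)|}{\lambda_1},A\Big\}^2,\qquad V(t):=\int_\Omega\psi|u(t)|^2 .
\]
Then $|\nabla\psi|^2\leq4\psi/\lambda_1^2$. The function $V$ is Lipschitz, and $V'=2\im\int\overline u\,\nabla\psi\cdot\nabla u$ almost everywhere. The closeness of $u(t)$ to a bubble gives
\begin{equation}\label{Vbound}
V(t)\geq\int\min\Big\{\frac{\lambda(t)}{\lambda_1}|y|,A\Big\}^2Q^2-o(1),\qquad V(t_2)\leq\eta^2\fv+o(1).
\end{equation}
Indeed, along any sequence, $(p(t)-p(t_2))/\lambda_1$ has a subsequence that either tends to infinity or converges to a vector tangent to the limiting half-space. In the first case $V\to A^2M_*$. In the second case we reflect, and use that a translation of the weight can only increase its integral against the radially decreasing function $Q^2$. In particular, $V$ is bounded below by a positive constant.

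Let $d:=\fc H_1/(\eta\lambda_1)$ and $\tau:=\pm\lambda_1\sqrt{d/(2V(t))}$. Then $\tau=O(\lambda_1^{1/2})$, so $e^{i\tau\psi}u(t)-u(t)$ is $o(1)$ in $H^1_{\lambda(t)}$. Lemma \ref{lem:lower} and the upper bound on $E(u(t))$ give, for $t_1$ close to $T$,
\[
-d\leq-\frac{\fc H_1}{\lambda(t)}\leq E(e^{i\tau\psi}u)-E(u)\leq\frac\tau2V'+\frac{2\tau^2V}{\lambda_1^2}=\frac\tau2V'+d .
\]
Using both signs, we get $|V'|\leq4d/|\tau|$, that is,
\[
\big|(\sqrt V)'\big|\leq\frac{2\sqrt{2d}}{\lambda_1}=\sigma_1\sqrt\fv\,\eta^{-\frac12}\lambda_1^{-\frac32}.
\]
By \eqref{Vbound} and the choice of $A$, we have $\sqrt{V(t_1)}-\sqrt{V(t_2)}\geq\eta(1-\eta)\sqrt\fv$ for $t_1$ close to $T$. This proves \eqref{step}.

Let $t$ be close to $T$ and let $j\geq0$. Take for $t_2$ the first time after $t$ at which $\lambda=\eta^{j+1}\lambda(t)$, and for $t_1$ the last earlier time at which $\lambda=\eta^j\lambda(t)$. These intervals lie in $[t,T)$ and have disjoint interiors. Summing \eqref{step} over $j$ gives
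\[
T-t\geq\frac{\eta^{3/2}(1-\eta)}{\sigma_1(1-\eta^{3/2})}\lambda(t)^{\frac32}.
\]
Let $t\nearrow T$, then $\eta\nearrow1$ and $H_1\searrow H_T$. We obtain
\[
\limsup_{t\nearrow T}\frac{\lambda(t)^{3/2}}{T-t}\leq\frac32\Big(\frac{8\fc H_T}\fv\Big)^{\frac12}=\Big(\frac{18\fc H_T}\fv\Big)^{\frac12}.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:GN}
There is $C=C(\Omega)$ such that every $v\in H^1(\Omega)$ satisfies
\[
\int_\Omega F(v)\leq\frac12\Big(\frac{\|v\|_2^2}{M_*}\Big)^{\frac2N}\Big(\|\nabla v\|_2^2+C\|v\|_2\|\nabla v\|_2+C\|v\|_2^2\Big).
\]
If $H>0$ at some point, in particular if $\Omega$ is bounded, then the inequality without the middle term is false for every $C$.
\end{corollary}

\begin{proof}
By homogeneity, it suffices to show that $E(v)\geq-C(1+\|\nabla v\|_2)$ when $M(v)=M_*$. Otherwise there are $v_n$ of mass $M_*$ with $E(v_n)/(1+\|\nabla v_n\|_2)\to-\infty$, and then $\|\nabla v_n\|_2\to\infty$. Lemma \ref{lem:conc} gives $\lambda_n\|\nabla v_n\|_2\to\|\nabla Q\|_2$, and Lemma \ref{lem:lower} gives $\lambda_nE(v_n)\geq-C$. This is a contradiction.

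Without the middle term, $E$ would be bounded below on $\{M=M_*\}$. Take $U_q$ with $b=0$ and $\beta=z=0$, at a point where $H>0$. By \eqref{mass}, a factor $1+O(h^{K+1})$ makes its mass equal to $M_*$. By \eqref{energy}, the energy of the resulting function tends to $-\infty$ as $\lambda\to0$.
\end{proof}

\section{Proof of Lemma \ref{lem:solve}}\label{app:solve}

\begin{proof}[Proof of Lemma \ref{lem:solve}]
The operator $L_\pm$ is self-adjoint with essential spectrum $[1,\infty)$. The Fredholm alternative gives a real solution $\phi$ that satisfies the Neumann condition. By elliptic regularity up to the boundary, $\phi\in H^k(\R^N_+)$ for every $k$. Thus $\phi$ is smooth on $\overline{\R^N_+}$ and tends to zero at infinity.

Extend $\phi$ and $g$ evenly to $\R^N$, and take $k\geq1$ with $|g|\lesssim|y|^{k-1}e^{-|y|}$ for $|y|\geq1$. The potential in $L_\pm$ decays exponentially, so
\[
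L_\pm\big(|y|^ke^{-|y|}\big)=(2k+N-1+o(1))|y|^{k-1}e^{-|y|}\qquad(|y|\to\infty).
\]
Outside a large ball the zeroth order coefficient of $L_\pm$ is positive. The maximum principle then gives $|\phi|\lesssim\langle y\rangle^ke^{-|y|}$.

Local elliptic estimates for the Neumann problem, on the unit balls intersected with $\R^N_+$, give a bound of the same type for every derivative of $\phi$. Since $e^{-|y|}\lesssim\langle y\rangle^{(N-1)/2}Q$, we conclude that $\phi\in\mathcal Y_0$.
\end{proof}

\end{document}
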